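# The D-affine flag varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every characteristic $p>0$, the flag varieties $G/P$ on which the Beilinson–Bernstein localization theorem holds for Grothendieck's differential operators. They are exactly the products of projective spaces, odd-dimensional quadrics and flag varieties of groups of rank two. We also construct, in characteristic 2, a smooth projective D-affine variety that is not homogeneous.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\mathcal D=\mathcal D_X$ be Grothendieck's sheaf of differential operators on a smooth variety $X$. A *D-module* is a quasi-coherent left $\mathcal D$-module. The variety is *D-affine* if every D-module is generated by its global sections and has no higher cohomology. In that case, taking global sections is an equivalence between D-modules and $\Gamma(X,\mathcal D)$-modules.

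In characteristic zero every flag variety is D-affine [BB]. Which ones are D-affine in characteristic $p$ has been open since Haastert's work of 1987; see the survey in [R2, §1.2]. The following was known.

* $\mathbb P^n$ and $SL_3/B$ are D-affine (Haastert [Ha]), and so is $Sp_4/B$ (Samokhin [Sa]).
* The quadric $Q_n$ is D-affine if $n$ is odd and $p\ge n$ (Langer [L1]).
* $\mathrm{Gr}(2,5)$ is not D-affine (Kashiwara–Lauritzen [KL]).
* $Q_{2m}$ is not D-affine if $m\geq2$ and $p\ge3$ (Rączka [R2]).
* D-affinity passes to products and to smooth images under fibrations (see [L2, R2]).

We solve the problem. Throughout, $G$ is semisimple and simply connected, and parabolic subgroups are reduced.

**Theorem A.** *For a flag variety $X=G/P$ in any characteristic $p>0$, the following are equivalent.*

1. *$X$ is D-affine.*
2. *$H^i_Y(X,\mathcal O_X)=0$ for every Schubert variety $Y\subset X$ and every $i\neq\operatorname{codim}Y$.*
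3. *$X$ is a product of varieties from the list*
$$\mathbb P^n,\qquad Q_{2m+1},\qquad G_2^{\rm ad},\qquad SL_3/B,\qquad Sp_4/B,\qquad G_2/B,$$
*where $G_2^{\rm ad}$ denotes the five-dimensional adjoint variety of $G_2$.*

In particular, the answer does not depend on $p$, and for simple $G$ the variety $G/B$ is D-affine exactly when $\operatorname{rank}G\le2$. The new positive cases are $G_2/B$, $G_2^{\rm ad}$ and the odd quadrics with $p<n$. The new negative cases include the incidence variety $\mathbb P(T_{\mathbb P^3})$, left open in [R2].

Condition (2) concerns Kempf's Grothendieck–Cousin complex, whose terms on $G/B$ are Arkhipov's contragradient quasi-Verma modules [Ar]. It says that the subcomplex formed by the cells of any Schubert variety is again a resolution. So this complex alone decides whether localization holds.

No smooth projective D-affine variety other than a flag variety was previously known, in any characteristic [Th, L2, Ru].

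**Theorem B.** *If $p=2$, there is a smooth Fano fourfold that is D-affine and whose automorphism group is not transitive.*

The usual way to prove D-affinity is to show that $F^r_*\mathcal O$ has no higher self-extensions. This is false for $G_2^{\rm ad}$ when $p\geq 11$ and $r=1$ (Kaneda [Ka]). We show instead that every self-extension is killed by further Frobenius pushforwards (§§5–7). Full flag varieties are reduced to partial ones using Arkhipov's chain of maps between quasi-Verma modules (§4). The negative results are in §3.

## 2. Preliminaries

Write $F$ for the absolute Frobenius and $q=p^r$. Line bundles $\mathcal L(\lambda)$ are globally generated for dominant $\lambda$. We use the following standard facts [J, BK, Ha].

**(F1)** $H^{>0}(G/P,\mathcal L(\lambda))=0$ for dominant $\lambda$, and $R\pi_*\mathcal O=\mathcal O$ for a projection $\pi$ between flag varieties.

**(F2)** Flag varieties are Frobenius split, and Schubert varieties are Cohen–Macaulay. Multiplication $H^0(\mathcal L(\lambda))\otimes H^0(\mathcal L(\mu))\to H^0(\mathcal L(\lambda+\mu))$ is onto for dominant $\lambda,\mu$.

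**(F3)** On $G/B$, the bundle $F^r_*\mathcal L((q-1)\rho+q\lambda)$ is a direct sum of copies of $\mathcal L(\lambda)$.

**(F4)** D-modules are equivalent to sequences of quasi-coherent sheaves $M_r$ with isomorphisms $M_r\cong F^*M_{r+1}$. For vector bundles $C,W$, the differential operators from $C$ to $W$ are
$$\operatorname{Diff}(C,W)=\bigcup_r\operatorname{Hom}(F^r_*C,F^r_*W).$$

For $C,W\in D^b(X)$ put
$$\operatorname{Ext}^i_\infty(C,W)=\varinjlim_r\operatorname{Ext}^i(F^r_*C,F^r_*W).$$
For vector bundles this is the cohomology of the sheaf of differential operators from $C$ to $W$. In particular, $H^i(X,\mathcal D)=\operatorname{Ext}^i_\infty(\mathcal O,\mathcal O)$.

**Lemma 2.1** (cf. [Ha]). *Every D-module on $G/P$ is globally generated over $\mathcal O$. Hence $G/P$ is D-affine if and only if $\operatorname{Ext}^{>0}_\infty(\mathcal O,\mathcal O)=0$.*

*Proof.* By pullback and (F1), it suffices to prove global generation on $G/B$. Every D-module is a quotient of a sum of modules
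$$\mathcal D\otimes\mathcal L(-\lambda)=\bigcup_r F^{r*}F^r_*\mathcal L(2(q-1)\rho-\lambda).$$
For large $q$, the line bundle on the right is a quotient of a sum of copies of $\mathcal L((q-1)\rho)$, whose pushforward is trivial by (F3). The second assertion follows by descending induction on the cohomological degree. ∎

Write $\omega_X^{-1}=\mathcal L(\kappa)$. Call a line bundle $\mathcal L(-\lambda)$ on $X=G/P$ *admissible* if $\lambda$ is dominant and $\mathcal L(\kappa-\lambda)$ is ample.

**Lemma 2.2** (cf. [R1]). *An admissible line bundle is a direct summand of $F^r_*\mathcal O$ for $r\gg0$.*

*Proof.* Maps $\mathcal L(-\lambda)\to F^r_*\mathcal O\to\mathcal L(-\lambda)$ are given by sections $s$ of $\mathcal L(q\lambda)$ and $g$ of $\mathcal L((q-1)\kappa-q\lambda)$. Their composite is the scalar $\operatorname{Tr}(sg)$. Both weights are dominant for large $q$. By (F2), the products $sg$ span $H^0(\omega^{1-q})$, and the trace is nonzero on this space. ∎

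**Lemma 2.3.** *Let $\varphi:Y\to Z$ be a finite purely inseparable surjection of smooth projective varieties. Then $\operatorname{Ext}^i_\infty(W,W)$ embeds in $\operatorname{Ext}^i_\infty(\varphi_*W,\varphi_*W)$. Every D-module on $Y$ is, as an $\mathcal O$-module, the pullback of one on $Z$.*

*Proof.* For some $e$ there is a morphism of schemes $\psi:Z\to Y$ with $\psi\varphi=F^e$. Use $F^e_*=\psi_*\varphi_*$ for the first assertion. Use $M=\varphi^*(\psi^*M_e)$ and (F4) for the second. ∎

## 3. The implications (1) ⇒ (2) ⇒ (3)

The first implication is the observation of [KL]. A Schubert variety $Y$ of codimension $c$ is Cohen–Macaulay. Hence the local cohomology sheaves $\mathcal H^i_Y(\mathcal O)$ vanish for $i\ne c$, by Peskine–Szpiro [PS, III.4.1]. Therefore $H^{c+i}_Y(X,\mathcal O)=H^i(X,\mathcal H^c_Y(\mathcal O))$ is the cohomology of a D-module.

Now assume (2). Since $F^r_*\mathcal O=\mathcal O$ as sheaves of abelian groups, Lemma 2.2 gives the stronger statement
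$$H^i_Y(X,\mathcal L)=0\qquad\text{for }\mathcal L\text{ admissible and }i\ne\operatorname{codim}Y.\tag{3.1}$$

Describe $X$ by its Dynkin diagram and the set $\Sigma$ of *marked* nodes, namely those whose fundamental weights generate $\operatorname{Pic}X$.

**Lemma 3.1.** *Condition (2) is preserved by unmarking nodes and by passing to a subdiagram.*

*Proof.* Unmarking gives a projection $\pi:X\to X'$, and $H^i_{\pi^{-1}Y}(X,\mathcal O)=H^i_Y(X',\mathcal O)$.

A subdiagram $J$ gives a smooth Schubert variety $Z\subset X$, the orbit of the base point under a Levi subgroup. Let $e$ be its codimension and $N$ its normal bundle. Let $\kappa_i$ and $\kappa'_i$ be the coefficients of the anticanonical weights of $X$ and $Z$. Since $N$ is globally generated, $0<\kappa'_i\le\kappa_i$ for $i\in\Sigma\cap J$. Therefore
$$\mathcal L=\mathcal L\Bigl(-\sum_{i\in\Sigma\cap J}(\kappa_i-\kappa_i')\omega_i\Bigr)$$
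is admissible, and $\mathcal L|_Z=\det N^{-1}$.

A central one-parameter subgroup of the Levi subgroup contracts an open neighbourhood of $Z$ onto $Z$. Locally over $Z$ this neighbourhood is $Z\times\mathbb A^e$, with positive weights on $\mathbb A^e$. This makes $\mathcal H^e_Z(\mathcal L)$ a graded $\mathcal O_Z$-module. Its extreme graded piece, locally spanned by $(t_1\cdots t_e)^{-1}$, is $\det N\otimes\mathcal L|_Z=\mathcal O_Z$. Thus for a Schubert variety $Y\subset Z$, the group $H^i_Y(Z,\mathcal O)$ is a direct summand of $H^{i+e}_Y(X,\mathcal L)$. Apply (3.1). ∎

### Picard rank one

Let $\mathcal O(1)$ be the ample generator of $\operatorname{Pic}X$ and write $\omega_X=\mathcal O(-\iota)$. For a minimal coset representative $w$, let $X_w$ be the Schubert variety of dimension $\ell(w)$ and $X^w$ the opposite one, of codimension $\ell(w)$.

Suppose that $u\ne v$ have the same length $c$, and that every representative of length $c+1$ is greater than $u$ in the Bruhat order. Then $U=X\setminus X^u$ contains $X_v$ and is a union of opposite cells of codimension at most $c$. Each such cell is cut out in an affine open set by at most $c$ equations. Hence $H^{>c}(U,-)$ vanishes on coherent sheaves, and
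$$H^c(U,\mathcal O(-j))\longrightarrow H^c(X_v,\mathcal O(-j))$$
is onto. For $0\le j<\iota$, the source vanishes by (3.1), applied to $Y=X$ and $Y=X^u$. So (2) implies
$$H^c(X_v,\mathcal O(-j))=0\qquad(0\le j<\iota).\tag{3.2}$$

On the other hand, $H^c(X_v,\mathcal O(-c-1))\ne0$. Indeed, for a finite separable linear projection $f:X_v\to\mathbb P^c$, this group is dual to $\operatorname{Hom}(f_*\mathcal O,\mathcal O)$, which contains the trace. Thus (2) fails whenever $c+1<\iota$.

We apply this to the following cases. The numbering is Bourbaki's, and $32$ means $s_3s_2$.

| Diagram, marked node | $u,\ v$ | Representatives of length $c+1$ | $c$ | $\iota$ |
|---|---|---|---|---|
| $D_{m+1},1$ $(m\ge2)$ | the two of length $m$ | one, above both | $m$ | $2m$ |
| $B_3$ or $C_3$, $2$ | $32,\ 12$ | $132,\ 232$ | 2 | 4 or 5 |
| $B_3$ or $C_3$, $3$ | $123,\ 323$ | $1323$ | 3 | 6 or 4 |
| $F_4,1$ | $2321,\ 4321$ | $12321,\ 42321$ | 4 | 8 |
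| $F_4,4$ | $3234,\ 1234$ | $43234,\ 13234$ | 4 | 11 |

We have $c+1<\iota$ except for $(C_3,3)$. In that case $X_v$ is the quadric $Q_3$, and $H^3(Q_3,\mathcal O(-3))\neq0$ contradicts (3.2). So (2) fails in every case of the table.

### Incidence varieties

Let $X=\{\sum x_iy_i=0\}\subset\mathbf P=\mathbb P^{m-1}\times\mathbb P^{m-1}$, with $m\ge4$. The Schubert variety
$$Y=\{x_1=x_2=y_3=\dots=y_m=0\}$$
has codimension $m-1$ in $X$.

For $a,b>-m$, the groups $H^*_Y(\mathbf P,\mathcal O(a,b))$ are concentrated in degree $m$. A basis consists of the Laurent monomials of bidegree $(a,b)$ having negative exponents in exactly the $m$ displayed variables. Thus $H^m_Y(X,\mathcal O(-2,2-m))$ is the cokernel of multiplication by $\sum x_iy_i$ from bidegree $(-3,1-m)$ to bidegree $(-2,2-m)$.

Each $x_iy_i$ involves a variable that is not displayed. So $(x_1x_2y_3\cdots y_m)^{-1}$ is not in the image. Since $\omega_X=\mathcal O(1-m,1-m)$, the bundle $\mathcal O(-2,2-m)$ is admissible, and (3.1) fails.

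### Proof of (2) ⇒ (3)

By Lemma 3.1 we may take $G$ simple. All flag varieties of groups of rank at most two are on the list, so assume that the rank is at least three. We apply Lemma 3.1 to each marked node.

* In types $A,D,E$, a marked node that is not an end node gives $(A_3,2)=(D_3,1)$. In types $D,E$, a marked end node gives some $(D_l,1)$. In type $A$, marking both ends gives an incidence variety. Only $\mathbb P^n$ remains.
* In types $B_n,C_n$, a marked node $2\le i\le n-2$ gives $(A_3,2)$. The nodes $n-1$ and $n$ give the second and third rows of the table. Only $Q_{2n-1}$ and $\mathbb P^{2n-1}$ remain.
* In type $F_4$, the nodes $2,3$ give the second row and the nodes $1,4$ give the last two rows. ∎

## 4. From partial to full flag varieties

For a simple reflection $s$, let $\pi_s:G/B\to G/P_s$ be the corresponding $\mathbb P^1$-bundle.

**Proposition 4.1.** *If every $G/P_s$ is D-affine, then so is $G/B$.*

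*Proof.* Let $d$ be the largest degree in which some D-module on $G/B$ has cohomology, and suppose $d>0$. Call a D-module *negligible* if its $H^d$ vanishes. Negligible modules are closed under sums, quotients and extensions. By Lemma 2.1, we obtain a contradiction once we show that $\mathcal D$ is negligible.

*Step 1: two left ideals.* Let $\mathcal J_s\subset\mathcal D$ be the left ideal of operators killing $\pi_s^{-1}\mathcal O$. Put $I_s=\Gamma(\mathcal J_s)$, so that $\mathcal J_s=\mathcal DI_s$. The module $\mathcal D/\mathcal J_s=\pi_s^*\mathcal D_{G/P_s}$ is negligible by hypothesis.

Fix a reduced word $w_0=s_1\cdots s_N$ and put $I=I_{s_N}\cdots I_{s_1}$. The left ideals $\mathcal DI_{s_j}\cdots I_{s_1}$ filter $\mathcal D/\mathcal DI$ by quotients of sums of the modules $\mathcal D/\mathcal J_{s_j}$. So $\mathcal D/\mathcal DI$ is negligible.

Let $\mathcal J\subset\mathcal D$ be the left ideal spanned by the composites $\theta\phi$, where $\phi\in\operatorname{Diff}(\mathcal O,\mathcal L(-\rho))$ is global and $\theta:\mathcal L(-\rho)\to\mathcal O$ is a local differential operator. It is a quotient of a sum of copies of the sheaf of such $\theta$. By (F3), the group $\operatorname{Ext}^d_\infty(\mathcal L(-\rho),\mathcal O)$ is a limit of sums of groups $H^d(\mathcal L(q\rho))=0$. So $\mathcal J$ is negligible.

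It remains to prove $\mathcal DI\subset\mathcal J$. Both subsheaves are $G$-equivariant, so it suffices to compare their fibres at the centre of the big cell $C_N$. The fibre of $\mathcal D$ there is the graded dual of $\mathcal O(C_N)$, with respect to the torus grading. Taking annihilators, we must prove:

$(*)$ If $f\in\mathcal O(C_N)$ is killed by $\operatorname{Diff}(\mathcal O,\mathcal L(-\rho))$, then $If=0$.

*Step 2: the point.* Let $x$ be a point and $0\neq v\in H^N_x(\mathcal O)$. We claim that some operator in $\operatorname{Diff}(\mathcal O,\mathcal L(-\rho))$ does not kill $v$.

For large $q$, sections of $\omega\otimes\mathcal L(q\rho)$ realize all jets at $x$ of any prescribed order. Choose a section $g$ such that $gv$ spans the socle of $H^N_x(\omega\otimes\mathcal L(q\rho))$. The Frobenius trace is nonzero on this socle. So $v$ is not killed by
$$F^r_*\mathcal O\xrightarrow{\ g\ }F^r_*(\omega\otimes\mathcal L(q\rho))\xrightarrow{\operatorname{Tr}}\omega\otimes\mathcal L(\rho)=\mathcal L(-\rho)\hookrightarrow F^r_*\mathcal L(-\rho),$$
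where the last map is a split inclusion given by (F3).

*Step 3: Arkhipov's chain.* Let $C_j$ be the Schubert cell of $s_1\cdots s_j$ and put $M_j=H^{N-j}_{C_j}(G/B,\mathcal O)$. As in [Ar, §4], there are boundary maps
$$\mathcal O(C_N)=M_N\to M_{N-1}\to\dots\to M_0.$$
Boundary maps are natural for all maps of sheaves of abelian groups, and in particular for differential operators.

The union $C_j\cup C_{j-1}$ is $\pi_{s_j}^{-1}(C)$ for a cell $C$. The kernel of $M_j\to M_{j-1}$ is therefore a quotient of $H^{N-j}_C(G/P_{s_j},\pi_{s_j*}\mathcal O)$, and is killed by $I_{s_j}$.

Let $f$ be as in $(*)$. Its image in $M_0$ is zero by Step 2. By induction, $I_{s_j}\cdots I_{s_1}f$ has zero image in $M_j$. The case $j=N$ is $(*)$. ∎

## 5. Complexes split by differential operators

Let $X$ be smooth and projective. A bounded complex $K$ of vector bundles is *right split* if there are differential operators $h:K^i\to K^{i-1}$ with $dh+hd=1$ in all degrees $i>0$. It is *left split* if this holds in all degrees $i<0$, and *split* if both conditions hold. The two conditions involve disjoint components of $h$, so a single $h$ then serves for both.

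By (F4), these conditions ask for an $\mathcal O$-linear homotopy on $F^r_*K$ for some $r$. So they are preserved by $F_*$. They are interchanged by the duality $K^\vee=\mathcal Hom(K,\omega_X)$, which commutes with $F_*$.

Fix a vector bundle $\mathcal T$ with $\operatorname{Ext}^{>0}(\mathcal T,\mathcal T)=0$, and let $\mathcal A\subset D^b(X)$ be the thick subcategory it generates. Each $W\in\mathcal A$ is represented by a bounded complex $K_W$ of summands of sums of copies of $\mathcal T$. This complex is unique up to homotopy, and morphisms in $\mathcal A$ are homotopy classes of chain maps. Call $W$ *right tame*, *left tame* or *tame* if $K_W$ is right split, left split or split, respectively.

Put
$$\Lambda=\operatorname{End}\mathcal T,\qquad A=\operatorname{Diff}(\mathcal T,\mathcal T),\qquad \Phi^i(W)=H^i\operatorname{Diff}(\mathcal T,K_W).$$
The complex $\operatorname{Diff}(\mathcal T,K_W)=\operatorname{Hom}(\mathcal T,K_W)\otimes_\Lambda A$ consists of projective $A$-modules, and $A$-linear maps between its terms are exactly differential operators. Hence
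$$W\text{ is right tame}\iff\Phi^{>0}(W)=0.$$
Similarly, $W$ is left tame if and only if $H^{>0}\operatorname{Diff}(K_W,\mathcal T)=0$. There is a Künneth spectral sequence
$$\operatorname{Tor}^\Lambda_a(\operatorname{Ext}^b(\mathcal T,W),A)\Longrightarrow\Phi^{b-a}(W).\tag{5.1}$$

**Lemma 5.1.**

(a) *Tameness, on either side, is preserved by extensions and direct summands.*

(b) *If $C$ is left tame and $W$ is right tame, then $H^i\operatorname{Diff}(K_C,K_W)=0$ for $i>0$. Consequently $\operatorname{Ext}^i(C,W)\to\operatorname{Ext}^i_\infty(C,W)$ is zero for $i>0$.*

(c) *A split complex of tame vector bundles is tame.*

*Proof.* Part (a) follows from the cohomological criteria above.

In (b), the complexes $\operatorname{Diff}(\mathcal T,K_C)$ and $\operatorname{Diff}(\mathcal T,K_W)$ are homotopy equivalent to complexes in degrees $\ge0$ and $\le0$, respectively. So every chain map between them of positive degree is null-homotopic. A homotopy by differential operators becomes $\mathcal O$-linear after some $F^r_*$.

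For (c), let $W$ be a tame vector bundle. Then $K_W$ is homotopy equivalent to $W$ by differential operators. Thus $\Phi^i(W)=0$ for $i\neq0$, and the natural map $\Phi^0(W)\to\operatorname{Diff}(\mathcal T,W)$ is an isomorphism. For a complex $K$ of such bundles, the filtration by degree gives $\Phi^i(K)=H^i\operatorname{Diff}(\mathcal T,K)$. This vanishes for $i>0$ if $K$ is split. The other side is symmetric. ∎

## 6. Odd quadrics

**Proposition 6.1.** *Let $X$ be $\mathbb P^n$, or $Q_n$ with $n$ odd. If $W$ is a vector bundle with $H^{>0}(X,W)=0$, then $\operatorname{Ext}^{>0}_\infty(W,W)=0$. In particular, $X$ is D-affine.*

*Proof.* Put $W_r=F^r_*W$, so that $H^i(W_r(j))=H^i(W(qj))$. By Serre vanishing and duality, for large $r$ we have
$$H^i(W_r(j))=0\ \ (0<i<n,\ j\in\mathbb Z),\qquad H^n(W_r)=H^0(W_r(-1))=0.\tag{6.1}$$
On $\mathbb P^n$, Horrocks' theorem shows that $W_r$ is a sum of bundles $\mathcal O(j)$ with $-n\le j\le0$. So it has no higher self-extensions. If $p=2$, projection from the nucleus is a purely inseparable double cover $Q_n\to\mathbb P^n$, and Lemma 2.3 applies.

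Now let $X=Q_n$, with $p$ odd and $n\ge3$. We use these facts about the spinor bundle $\mathcal S$ [L1, §§1–2; Ac, §1].

* $\mathcal S$ is stable, $\mathcal S^*=\mathcal S(1)$, and $H^0(\mathcal S(t))\ne0$ exactly when $t\ge1$.
* The bundles with no intermediate cohomology in any twist are the sums of bundles $\mathcal O(j)$ and $\mathcal S(t)$.
* $\operatorname{Ext}^1(\mathcal S(t'),\mathcal S(t))$ vanishes unless $t'=t+1$. In that case it is spanned by a sequence
$$\sigma_t:\quad0\to\mathcal S(t)\to\mathcal O(t)^{\oplus 2^{(n+1)/2}}\to\mathcal S(t+1)\to0.$$

By [Ac, Theorem 2], $F_*(\mathcal S(a))$ is a sum of line bundles and copies of $\mathcal S(t)$, where $t=t(a)$ is the unique integer with
$$\tfrac12n(p-1)-p+1\le a-tp\le\tfrac12n(p-1).$$
So $t(a+1)=t(a)$, and $F_*\sigma_a$ splits, unless
$$2a+n=p\,(2t(a)+n).$$
In the latter case, the class of $F_*\sigma_a$ is a matrix of scalar multiples of $\sigma_{t(a)}$.

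Since $n$ is odd, $2a+n\neq0$. Induction on its $p$-adic valuation shows that every $\sigma_a$ splits after some $F^r_*$. (For even $n$, the fixed point $a=-n/2$ is the obstruction found in [R2].)

Take $\mathcal T=\mathcal S(1-n)\oplus\bigoplus_{j=1-n}^0\mathcal O(j)$. The facts above and Serre duality give $\operatorname{Ext}^{>0}(\mathcal T,\mathcal T)=0$. For $\mathcal S$ itself, use $\operatorname{Ext}^i(\mathcal S,\mathcal S)=\operatorname{Ext}^1(\mathcal S,\mathcal S(i-1))$ for $0<i<n$.

By (6.1), the summands of $W_r$ are $\mathcal O(j)$ with $1-n\le j\le0$ and $\mathcal S(t)$ with $1-n\le t\le1$. Splicing $\sigma_{1-n},\dots,\sigma_{t-1}$ shows that these $\mathcal S(t)$ are tame. So $W_r$ is tame for all large $r$, and Lemma 5.1(b) finishes the proof. ∎

## 7. The adjoint variety of $G_2$

Let $G$ have type $G_2$, with short simple root $\alpha_1$. Put $X=G_2^{\rm ad}=G/P$, where $P=P_{s_1}$. The other minimal parabolic gives $G/P_{s_2}=Q_5$.

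**Proposition 7.1.** *$X$ is D-affine in every characteristic.*

For $p=3$, the special isogeny of $G$ induces a finite purely inseparable map $\varphi:X\to Q_5$. The vector bundle $\varphi_*\mathcal O$ has no higher cohomology, so Lemma 2.3 and Proposition 6.1 apply. From now on, $p\ne3$.

### 7.1. Bundles and cohomology

Write $(a,b)=a\omega_1+b\omega_2$. Then
$$s_1(a,b)=(-a,a+b),\qquad s_2(a,b)=(a+3b,-b),\qquad |(a,b)|^2=a^2+3ab+3b^2.$$
Let $E$ and $\mathcal O(1)$ be the pushforwards of $\mathcal L(1,0)$ and $\mathcal L(0,1)$ from $G/B$. Then $E$ has rank two, $E^*=E(-1)$ and $\omega_X=\mathcal O(-3)$. The bundle $S^a(b)=\operatorname{Sym}^aE\otimes\mathcal O(b)$ is the pushforward of $\mathcal L(a,b)$ and has the same cohomology. There are exact sequences
$$0\to S^{a-1}(1)\to E\otimes S^a\to S^{a+1}\to0.\tag{7.1}$$

We need the following cohomology.

* $S^a(b)$ has only $H^0$ when $b\ge0$.
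* There is no cohomology for any $S^a(-1)$, for $S^a(-2)$ with $a\le2$, or for $S^a(-3)$ with $1\le a\le3$.
* $S^a(-2)$ with $a\ge3$ has only $H^1$, and this is $k$ when $a=3$.
* $S^4(-3)$ has only $H^2=k$.

These follow from (F1) and two rules valid in all characteristics [J, II.5.4]. If $\langle\lambda+\rho,\alpha_i^\vee\rangle=0$, then $\mathcal L(\lambda)$ has no cohomology. If this number is $-1$ or $-2$, then $H^j(\mathcal L(\lambda))=H^{j-1}(\mathcal L(s_i\cdot\lambda))$. For $E(-3)$ and $S^2(-3)$, also use Serre duality and (7.1), noting that $E(-3)=E(-1)^\vee$ and $E\otimes E(-3)=(E\otimes E(-2))^\vee$.

It follows that
$$\mathcal T=E(-1)\oplus\mathcal O(-1)\oplus E(-2)\oplus\mathcal O(-2)\oplus E(-3)$$
satisfies $\operatorname{Ext}^{>0}(\mathcal T,\mathcal T)=0$. (Together with $\mathcal O$, these bundles form Kuznetsov's exceptional collection [Ku].) We use the notions of §5 for this $\mathcal T$. Since $\mathcal T^\vee\cong\mathcal T$, duality interchanges left and right tameness.

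### 7.2. Eight composition factors

Call an irreducible homogeneous bundle with highest weight $\mu$ *small* if $|\mu+\rho|^2<|\rho|^2=7$. There are eight of them: the five summands of $\mathcal T$, and those with $\mu=(2,-2),(2,-3),(3,-3)$.

Let $V=H^0(E)$, which has dimension seven. The bundle $V\otimes\mathcal O$ has an equivariant filtration with pieces
$$E(-1),\qquad N,\qquad E,\tag{7.2}$$
listed from subbundle to quotient. Here $N$ has the same composition factors as $S^2(-1)$, and equals $S^2(-1)$ when 2 is invertible.

Tensor (7.2) successively with $\mathcal O(-1)$, $\mathcal O(-2)$ and $E(-2)$. All composition factors are small, and at each step exactly one of the last three small bundles appears for the first time, with multiplicity one. Hence all small bundles lie in $\mathcal A$.

**Lemma 7.2.** *The bundles $F^r_*\mathcal T$ and $R_r=F^r_*\mathcal O/\mathcal O$ are iterated extensions of small bundles. In particular, they lie in $\mathcal A$.*

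*Proof.* We use the representation theory of the Frobenius kernel $G_r$ [J, II.9]. Let $T$ be the maximal torus. If a bundle has fibre the $P$-module $M$, then its pushforward under $F^r$ is associated with $\operatorname{ind}_P^{G_rP}M$.

A composition factor of this module has the form $L(\lambda_0)\otimes L_P(\mu)^{(r)}$, where $\lambda_0$ is $q$-restricted and $L_P(\mu)$ is a simple $P$-module. It contributes a sum of copies of the irreducible bundle of highest weight $\mu$.

Over $G_rT$, the induced module embeds in a module filtered by the modules $\widehat Z(\lambda)=\operatorname{ind}_{B_rT}^{G_rT}\lambda$, where $\lambda$ runs over the weights of $M$. So $L(\lambda_0)\otimes q\mu$ is a composition factor of one such $\widehat Z(\lambda)$.

Tensor with $L'=L((q-1)\rho-\lambda_0)$. Then $\mathrm{St}_r\otimes q\mu$ is a composition factor of some $\widehat Z(\lambda+\nu)$, with $\nu$ a weight of $L'$. These two modules have the same dimension, so they are equal. Comparing highest weights gives
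$$q(\mu+\rho)=\lambda+\rho+\nu,\qquad|\nu|\le(q-1)|\rho|.$$
Every weight $\lambda$ of the fibre of $\mathcal T$ satisfies $|\lambda+\rho|<|\rho|$, and then $|\mu+\rho|<|\rho|$.

For $\lambda=0$ we get $|\mu+\rho|\le|\rho|$. Equality forces $\nu=(q-1)\rho$ and $\lambda_0=\mu=0$. The weight $0$ occurs just once in $\widehat Z(0)$, and it corresponds to the subbundle $\mathcal O$. ∎

We have $F^r_*\mathcal O=\mathcal O\oplus R_r$. By (F1), there are no higher extensions between $\mathcal O$ and $F^r_*\mathcal O$ in either direction. By Lemmas 2.1 and 5.1(b), **it suffices to prove that every $R_r$ is tame.**

### 7.3. The case $p\ge5$

By Lemmas 7.2 and 5.1(a), it suffices to show that $S^2(-2)$, $S^2(-3)$ and $S^3(-3)$ are tame. We construct splittings over $\mathbb Z[1/6]$ and reduce them modulo $p$.

As in [BB], we use the Casimir element $\Omega$. It acts by differential operators on homogeneous bundles and commutes with equivariant maps. Normalize it to act on $S^a(b)$ by $|(a,b)+\rho|^2$.

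On the three pieces of $V\otimes\mathcal O(-1)$ its eigenvalues are $1,3,4$. On those of $V\otimes\mathcal O(-2)$ they are $4,3,1$. The differences are units, so polynomials in $\Omega$ split both filtrations. The complexes
$$E(-2)\to V\otimes\mathcal O(-1)\to E(-1),\qquad E(-3)\to V\otimes\mathcal O(-2)\to E(-2),$$
placed in degrees $-1,0,1$, are therefore split. Hence $S^2(-2)$ and $S^2(-3)$ are tame.

For $V\otimes E(t-2)$, the pieces of the filtration and the eigenvalues are as follows.

| Piece | Eigenvalues of $\Omega$ |
|---|---|
| $S^2(t-3)\oplus\mathcal O(t-2)$ | $3-3t+3t^2,\quad 1-3t+3t^2$ |
| $S^3(t-3)\oplus E(t-2)$ | $4+3t^2,\quad 1+3t^2$ |
| $S^2(t-2)\oplus\mathcal O(t-1)$ | $3+3t+3t^2,\quad 1+3t+3t^2$ |

At $t=0$ the eigenvalues collide. We will separate the pieces by differentiating in $t$. Put $f(x)=(x-1)(x-3)(x-4)$.

*Claim: $f(\Omega)=0$ on $V\otimes E(-2)$.*

This can be checked over $\mathbb C$. The operator $f(\Omega)$ preserves the filtration and vanishes on its pieces. If it were nonzero, it would induce a nonzero invariant differential operator from one irreducible constituent to a lower one with the same eigenvalue. The source would be $\mathcal O(-1)$, $E(-2)$ or $S^2(-2)$.

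Invariant operators correspond to homomorphisms of generalized Verma modules. So $M_{\mathfrak p}(\lambda)$ would be reducible for some $\lambda+\rho\in\{(1,0),(2,-1),(3,-1)\}$.

Consider the weights $s_\beta(\lambda+\rho)$, where $\beta\ne\alpha_1$ is a positive root with $\langle\lambda+\rho,\beta^\vee\rangle>0$. By Jantzen's criterion [Hu, §9.13], $M_{\mathfrak p}(\lambda)$ is simple if those not fixed by $s_1$ are paired off by $s_1$. The weights are:
$$\begin{aligned}(1,0):&\quad(2,-1),\ (-2,1),\ (1,-1),\ (-1,0);\\(2,-1):&\quad(1,-1),\ (-1,0);\\(3,-1):&\quad(3,-2),\ (-3,1),\ (0,-1).\end{aligned}$$
So all three modules are simple, which proves the claim.

Let $\sigma$ be a local generator of $\mathcal O(1)$. Then $\sigma^{-t}f(\Omega)\sigma^t$ is a local differential operator on $V\otimes E(-2)$. It is polynomial in $t$ over $\mathbb Z[1/6]$, because the Lie algebra acts by first-order operators. By the claim,
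$$\sigma^{-t}f(\Omega)\sigma^t\equiv t\,\Theta\pmod{t^2}.$$
Replacing $\sigma$ by $u\sigma$ conjugates the left side by $u^t$. This conjugation is the identity modulo $t$, so $\Theta$ does not change. Thus $\Theta$ is a global differential operator, and it preserves the filtration.

The discriminant of $f$ is a unit, so $f'(\Omega)$ is invertible. By the table, $f'(\Omega)^{-1}\Theta$ acts on the three pieces by $-3,0,3$. Polynomials in this operator split the filtration. Therefore
$$S^2(-3)\oplus\mathcal O(-2)\to V\otimes E(-2)\to S^2(-2)\oplus\mathcal O(-1)$$
is a split complex of tame bundles, with cohomology $S^3(-3)\oplus E(-2)$. By Lemma 5.1, $S^3(-3)$ is tame.

### 7.4. The case $p=2$

Put $E'=F^*E$. Then $E\otimes E'=S^3$, and there are exact sequences
$$0\to E'(j)\to S^2(j)\to\mathcal O(j+1)\to0,$$
where the last map is $xy\mapsto x\wedge y$. For $j=0$, this map is nonzero on global sections. It is therefore onto on them, since $H^0(\mathcal O(1))$ is the simple adjoint module. By (F2), it is onto on global sections for all $j\ge0$.

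So $E'(j)$ has no higher cohomology for $j\ge0$ or $j=-2,-3$, while $E'(-1)$ has only $H^1=k$.

The five components of $\operatorname{Ext}^*(\mathcal T,W)$ and of $\operatorname{Ext}^*(\mathcal T,F_*W)$ are, respectively, the cohomology of $W$ tensored with
$$E,\ \mathcal O(1),\ E(1),\ \mathcal O(2),\ E(2)\qquad\text{and}\qquad E',\ \mathcal O(2),\ E'(2),\ \mathcal O(4),\ E'(4).$$
Let $M_1$ and $M_2$ be the one-dimensional right $\Lambda$-modules attached to the summands $E(-1)$ and $E(-2)$. The cohomology in §7.1 and the sequences (7.1) give this table.

| Object | Nonzero $\operatorname{Ext}^i(\mathcal T,-)$ for $i>0$ |
|---|---|
| $F_*\mathcal O,\ F_*(\mathcal O(-2)),\ F_*(E(-1)),\ F_*(E(-3))$ | none |
| $F_*(\mathcal O(-1)),\ F_*(E(-2))$ | $\operatorname{Ext}^1=M_1$ |
| $S^3(-3)$ | $\operatorname{Ext}^1$, and $\operatorname{Ext}^2=M_1$ |
| $F_*(E\otimes E(-3))$ | $\operatorname{Ext}^2=M_1$ |
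| $E\otimes E(-3),\ F_*(\mathcal O(-3))$ | $\operatorname{Ext}^1=M_2$ |

By (F3), $F_*(E(-1))$ is a sum of copies of $\mathcal O(-1)$, and $F_*(S^3(-3))$ is a sum of copies of $E(-2)$.

*Step 1: $M_1\otimes_\Lambda A=0$.* Let $K$ be the kernel of $V\otimes\mathcal O(-1)\to E(-1)$. After applying $F_*$, the obstruction to splitting this surjection lies in a sum of copies of
$$\operatorname{Ext}^1(\mathcal O(-1),F_*K)=H^1(K(2))=\operatorname{coker}\bigl(V\otimes H^0(\mathcal O(1))\to H^0(E(1))\bigr)=0.$$
So the surjection has a section by a differential operator. Hence $-\otimes_\Lambda A$ kills the cokernel of $\operatorname{Hom}(\mathcal T,V\otimes\mathcal O(-1))\to\operatorname{Hom}(\mathcal T,E(-1))$. The module $M_1$ is a quotient of this cokernel.

*Step 2: $F_*$ preserves tameness and detects right tameness.* By Step 1, the table and (5.1), $F_*\mathcal T$ is right tame. It is self-dual, so it is tame. Lemma 5.1(c), applied to $F_*K_W$, now shows that $F_*$ preserves tameness.

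Hence every $F^r_*\mathcal T$ is tame, and $\operatorname{Ext}^{>0}_\infty(\mathcal T,\mathcal T)=0$ by Lemma 5.1(b). By induction on the lengths of the complexes, the natural map
$$H^i\operatorname{Diff}(K_C,K_W)\to\operatorname{Ext}^i_\infty(C,W)$$
is then an isomorphism for all $C,W\in\mathcal A$. If $W\in\mathcal A$ and $F_*W$ is right tame, Lemma 5.1(b) gives
$$\Phi^i(W)=\operatorname{Ext}^i_\infty(\mathcal T,W)=\operatorname{Ext}^i_\infty(F_*\mathcal T,F_*W)=0\qquad(i>0).$$
So $W$ is right tame.

*Step 3: $\operatorname{Tor}_1^\Lambda(M_1,A)=0$.* The bundle $S^3(-3)$ is right tame by Step 2, because its pushforward is a sum of copies of $E(-2)$. Its top Ext group is $\operatorname{Ext}^2=M_1$. So the term $\operatorname{Tor}_1^\Lambda(M_1,A)$ of (5.1) survives and is a subquotient of $\Phi^1=0$.

*Step 4: $M_2\otimes_\Lambda A=0$.* By Steps 1 and 3, the table and (5.1), $F_*(E\otimes E(-3))$ is right tame. By Step 2, so is $E\otimes E(-3)$. The table then gives $M_2\otimes_\Lambda A=\Phi^1(E\otimes E(-3))=0$.

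*Step 5.* The bundles $R_1$ and $R_1^\vee$ lie in $\mathcal A$. They are summands of $F_*\mathcal O$ and $F_*(\mathcal O(-3))$, respectively. By the table and Step 4, both are right tame. So $R_1$ is tame. Finally, $R_r$ is an iterated extension of $R_1,F_*R_1,\dots,F^{r-1}_*R_1$, and is therefore tame.

This proves Proposition 7.1. ∎

## 8. Proofs of the theorems

**Proof of Theorem A.** The implications (1) ⇒ (2) ⇒ (3) were proved in §3. Propositions 6.1 and 7.1 show that $\mathbb P^n$, $Q_{2m+1}$ and $G_2^{\rm ad}$ are D-affine.

For $SL_3$, $Sp_4$ and $G_2$, the two varieties $G/P_s$ are, respectively,
$$(\mathbb P^2,\mathbb P^2),\qquad(\mathbb P^3,Q_3),\qquad(Q_5,G_2^{\rm ad}).$$
So Proposition 4.1 gives the three full flag varieties. Products follow from $\mathcal D_{X\times X'}=\mathcal D_X\boxtimes\mathcal D_{X'}$, the Künneth formula and Lemma 2.1. ∎

**Proof of Theorem B.** Let $p=2$, and let $\beta,\beta'$ be non-proportional symplectic forms on $k^4$. Let $Z=Sp(\beta)/B$ be the variety of pairs consisting of a point of $\mathbb P^3$ and a $\beta$-isotropic line through it.

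Choose a quadratic form $g$ with polar form $\beta'$. The quadric $Q=\{z^2=g(v)\}\subset\mathbb P^4$ is smooth, and forgetting $z$ is a purely inseparable double cover $Q\to\mathbb P^3$. Put
$$Y=Z\times_{\mathbb P^3}Q.$$
This is a $\mathbb P^1$-bundle over $Q$, so it is a smooth fourfold. The projection $\varphi:Y\to Z$ is finite and purely inseparable, and
$$\varphi_*\mathcal O_Y=\mathcal O\oplus\mathcal L(-\omega_1),\qquad\omega_Y^{-1}=\varphi^*\mathcal L(2\rho-\omega_1).$$
In particular, $Y$ is Fano.

*$Y$ is D-affine.* Both summands of $\varphi_*\mathcal O_Y$ are admissible. Lemma 2.2 and Theorem A therefore give $\operatorname{Ext}^{>0}_\infty(\varphi_*\mathcal O,\varphi_*\mathcal O)=0$. By Lemmas 2.3 and 2.1, we have $H^{>0}(Y,\mathcal D_Y)=0$, and every D-module on $Y$ is globally generated. Descending induction on the cohomological degree shows that $Y$ is D-affine.

*$Y$ is not homogeneous.* The variety $Y$ has Picard rank two. Its two extremal rays are spanned by the fibres of its maps to $Q$ and to the variety of $\beta$-isotropic lines. A subgroup $H\subset\operatorname{Aut}Y$ of index at most two preserves both families of fibres.

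The group $H$ acts on $Q$. It therefore acts on $\mathbb P^3$, preserving $\beta'$ up to scalars. The second family of fibres maps onto the family of $\beta$-isotropic lines, so $H$ also preserves $\beta$ up to scalars.

Write $\beta'(x,y)=\beta(ux,y)$. The operator $u$ is not scalar, and $H$ permutes its eigenspaces. Their union defines a nonempty proper closed $H$-stable subset of $\mathbb P^3$, and its preimage is such a subset of $Y$. Hence $\operatorname{Aut}Y$ is not transitive. ∎
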